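\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cl}{\overline}
\newcommand{\ang}[1]{\langle #1\rangle}

\title[Counterexamples to Massey Vanishing in every length]{Counterexamples to the Massey Vanishing Conjecture in every length $n\geq 5$}
\author{Claude}
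\date{Autonomous unpublished manuscript}
\subjclass[2020]{12G05; 55S30, 17B56}

\begin{document}

\begin{abstract}
We disprove the Massey Vanishing Conjecture for every $n\geq 5$ and every prime $p>n(n+1)(n+2)/6$. For each such pair we construct a finitely generated extension of $\C$ over which some $n$-fold Massey product modulo $p$ is defined and does not vanish.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a field with absolute Galois group $\Gamma_F$, and let $p$ be a prime. To characters $\chi_1,\dots,\chi_n\in H^1(F,\Z/p\Z)$ one attaches their Massey product $\ang{\chi_1,\dots,\chi_n}$, a subset of $H^2(F,\Z/p\Z)$. The product is \emph{defined} when this subset is not empty, and it \emph{vanishes} when $0$ belongs to it.

A theorem of Dwyer \cite{Dw} turns both conditions into embedding problems. Let $U$ be the group of upper unitriangular matrices of size $n+1$, and let $\cl U$ be its quotient by the center. The product vanishes if and only if some continuous homomorphism $\Gamma_F\to U(\F_p)$ has superdiagonal $(\chi_1,\dots,\chi_n)$. It is defined if and only if the same is true with $\cl U(\F_p)$ in place of $U(\F_p)$. We use Massey products only through this criterion. The following conjecture was made in \cite{MT17,MT16}.

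\begin{conj}[Min\'a\v c--T\^an]\label{conj}
Let $n\geq 3$ and let $p$ be a prime. Over any field $F$, a Massey product of $n$ classes in $H^1(F,\Z/p\Z)$ which is defined must vanish.
\end{conj}

The main results on this conjecture are as follows.
\begin{itemize}
\item[--] It is true for $n=3$ and all $p$, by work of Hopkins--Wickelgren \cite{HoW}, Min\'a\v c--T\^an \cite{MT17,MT16}, Matzri \cite{Ma} and Efrat--Matzri \cite{EM}.
\item[--] It is true over number fields for all $n$ and $p$, by Harpaz--Wittenberg \cite{HW}; the case $n=4$, $p=2$ is in \cite{GMT}.
\item[--] It is true over fields with a primitive $p$-th root of unity and finitely many $p$-th power classes, by Quadrelli \cite{Qu} and Pstr\k{a}gowski \cite{Ps}.
\item[--] It is true for $n=4$ and $p=2$, by Merkurjev--Scavia \cite{MS}.
\item[--] It is false for $n=4$ and every odd $p$, by Min\'a\v c--T\^an--Tho \cite{MTT}.
\end{itemize}

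As is pointed out in \cite[\S 1.3]{MTT}, a counterexample cannot be lengthened by appending characters: if a Massey product is defined, then all its proper consecutive subproducts vanish. Each length is thus a separate problem, and that paper asks what happens for $n>4$. We treat all these lengths at once.

\begin{thm}\label{main}
Let $n\geq 5$, and let $p>n(n+1)(n+2)/6$ be a prime. There exist a finitely generated field extension $F/\C$ and linearly independent $\chi_1,\dots,\chi_n\in H^1(F,\Z/p\Z)$ such that $\ang{\chi_1,\dots,\chi_n}$ is defined and does not vanish. Moreover, it does not vanish over any finite extension of $F$ of degree prime to $p$.
\end{thm}

Together with the results quoted above for $n=3$ and $n=4$, this gives the following.

\begin{cor}
For $n=3$, Conjecture \ref{conj} holds for all primes. For each $n\geq4$, it fails for all but finitely many primes.
\end{cor}

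For a given $n\geq5$, our method says nothing about the remaining small primes, and in particular nothing about $p=2$.

Here is an outline of the proof of Theorem \ref{main}. Let $G$ be the quotient of $U$ obtained by deleting the entries $(1,n+1)$ and $(2,n+1)$.
\begin{enumerate}
\item The field $F$ is the function field of a Severi--Brauer scheme $X$ over an approximation of $BG(\F_p)$. The nilmanifold $M=G(\Z)\backslash G(\R)$ maps to $X(\C)$. If the Massey product vanished, we would get a manifold $Y$ of degree prime to $p$ over $M$, with a branched $U(\F_p)$-covering. We encode this covering by a connection with coefficients in $\F_p$, whose curvature is concentrated along the branch locus (Section \ref{prelim}).
\item Nothing is known about the branch locus or its inertia groups. Nevertheless, we construct an integral over $Y$ which satisfies Stokes' formula for a class of Lie algebra cochains that we call \emph{admissible} (Proposition \ref{key}). Admissibility is a condition on centralizers of matrices. The only error term is a $2$-form $\delta$, which comes from inertia in three entries at the top right corner.
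\item The superdiagonal is all that the covering is known to share with the universal covering of $M$. Starting from it and moving up one row at a time, we show that the product of the entries $(2,4),\dots,(2,n)$ pairs nontrivially with the corresponding torus in $M$ (Proposition \ref{rows}).
\item This forces $\delta$ to be nonzero on a certain cycle. The relation in position $(1,n+1)$, which distinguishes $U$ from $\cl U$, forces it to be zero there (Section \ref{final}).
\end{enumerate}

The closest earlier work is \cite{MTT}, whose examples are also function fields of Severi--Brauer varieties. The proof there computes the degree of a resultant, and is unrelated to the one given here. Quotients by finite groups were used by Ekedahl \cite{Ek} to produce nonvanishing Massey products on projective varieties; over a function field one must in addition allow arbitrary ramification. We use polynomial forms in the sense of Whitney and Sullivan \cite{Su}, with bounded denominators as in the work of Cenkl--Porter \cite{CP}. The products of the entries of a row are among the cocycles studied by Kostant \cite{Ko}.

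\subsection*{Notation}
We fix $n\geq5$ and a prime $p>w:=n(n+1)(n+2)/6$, and we put $[1,j]=\{1,\dots,j\}$. Let $\fn$ be the algebra of strictly upper triangular matrices of size $n+1$ over $\F_p$, with standard basis $e_{ij}$ and dual basis $u_{ij}$. Set $a_k=u_{k,k+1}$ and $\fn'=\bigcap_k\ker a_k$. The exterior algebra $\Lambda\fn^*$ has the differential $du_{ij}=-\sum_k u_{ik}u_{kj}$.

Let $\fg$ be the quotient of $\fn$ by the two-sided ideal spanned by $e_{1,n+1}$ and $e_{2,n+1}$, and let $\nu=\dim\fg$. We denote the coordinates on $\fg$ by $u^0_{ij}$ and $a^0_k$, and the exterior product of all the $u_{ij}^0$ by $\vol$. For $\Sigma\subset[1,n]$ we set
\[a_\Sigma=\bigwedge_{k\in\Sigma}a_k,\qquad \fg_\Sigma=\bigcap_{k\in\Sigma}\ker a_k^0\subset\fg.\]
The elements $e_{ij}$, $u_{ij}$ and $u^0_{ij}$ have \emph{weight} $j-i$. The weight of $\vol$ is $w_0:=w-2n+1$. We regard $U$, $\cl U$ and $G$ as group schemes over $\Z$.

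\section{Preliminaries}\label{prelim}

\subsection{The field}
The nilmanifold $M=G(\Z)\backslash G(\R)$ is closed, orientable and of dimension $\nu$. The invariant form $\vol$ has integral $\pm1$ on it.

\begin{lemma}\label{field}
There exist a smooth complex variety $X$, a connected $G(\F_p)$-torsor over $X$, and a continuous map $f\colon M\to X(\C)$ with the following properties.
\begin{enumerate}
\item[(a)] Over $F=\C(X)$, the torsor lifts to a $\cl U(\F_p)$-torsor.
\item[(b)] Its pullback to $M$ is induced from the covering $G(\R)\to M$ by the reduction map $G(\Z)\to G(\F_p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The kernel of $\cl U(\F_p)\to G(\F_p)$ is central and is generated by $1+e_{2,n+1}$. Choose a complex representation $V$ of $\cl U(\F_p)$, of dimension $>\nu$, on which this element acts as the scalar $e^{2\pi i/p}$. Choose a representation $W$ of $G(\F_p)$ whose free locus $W^\circ$ has complement of codimension $>\nu$. Put
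\[X=(W^\circ\times\mathbb P(V))/G(\F_p).\]
The quotient $(W^\circ\times(V\setminus 0))/\cl U(\F_p)$ is a $\mathbb G_{\mathrm m}$-torsor over $X$. It has a rational section, and this proves (a).

For (b) we need sections of the flat bundles over $M$ with fibers $W^\circ$ and $\mathbb P(V)$. The first exists by general position. Extend the action of $\cl U(\Z)$ on $V$ to the group $\cl U(\Z)\cdot(1+\R e_{2,n+1})$, by letting $1+re_{2,n+1}$ act as $e^{2\pi ir/p}$. The quotient of $\cl U(\R)\times V$ by this group is a vector bundle over $M$, and its projectivization is the second flat bundle. Since its rank exceeds $\nu$, it has a nowhere vanishing section.
\end{proof}

Let $\chi_1,\dots,\chi_n\in H^1(F,\Z/p\Z)$ be the superdiagonal entries of the torsor. They are linearly independent, and $\ang{\chi_1,\dots,\chi_n}$ is defined by (a). \emph{For the rest of the paper we assume that this product vanishes over a finite extension $F'/F$ of degree prime to $p$.} We will reach a contradiction.

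\begin{lemma}\label{manifold}
There exist a closed oriented $\nu$-manifold $Y$, a map $Y\to M$ of degree prime to $p$, finitely many closed connected cooriented submanifolds $D_\alpha\subset Y$ of codimension $2$ in general position, and a principal $U(\F_p)$-covering of $Y\setminus\bigcup D_\alpha$ with the following property: the $(\Z/p\Z)^n$-covering given by its superdiagonal is the pullback of the corresponding covering of $M$.
\end{lemma}

\begin{proof}
By resolution of singularities, there are a smooth variety $X'$ with function field $F'$, a proper morphism $\pi\colon X'\to X$ and a simple normal crossing divisor $E\subset X'$, such that the given $U(\F_p)$-torsor over $F'$ extends to $X'\setminus E$ and $\pi$ is finite \'etale over $X\setminus\pi(E)$. After a homotopy, $f$ is smooth and transverse to the restrictions of $\pi$ to $X'$ and to all intersections of components of $E$. Let $Y=M\times_{X(\C)}X'(\C)$, and let the $D_\alpha$ be the connected components of the preimages of the components of $E$. An orientation of $M$ and the complex structures provide the orientations. The degree of $Y\to M$ is $[F':F]$.
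\end{proof}

\subsection{Polynomial forms}
Let $\sigma$ be a simplex with barycentric coordinates $t_a$. A \emph{form} on $\sigma$ is an algebraic differential form over $\F_p$ on the affine space $\sum t_a=1$. By a point of $\sigma$ we will mean an $\cl\F_p$-point of this space whenever we evaluate a form. A form has \emph{size} $\leq m$ if it is a polynomial of degree $\leq m$ in the $t_a$ and $dt_a$.

We also use forms on $[0,1]^q\times\sigma$, where the cube has coordinates $\lambda_1,\dots,\lambda_q$. For these, size $\leq m$ means degree $\leq m$ in the $t_a,dt_a$, and also degree $\leq m$ in each pair $\lambda_i,d\lambda_i$ separately. The formulas
\[\int_{\Delta^q}t_1^{m_1}\cdots t_q^{m_q}\,dt_1\cdots dt_q=\frac{m_1!\cdots m_q!}{(m_1+\dots+m_q+q)!},\qquad \int_0^1\lambda^m\,d\lambda=\frac1{m+1}\]
define the integral, with values in $\F_p$, of any form of size $<p$. Stokes' formula holds for such forms, as one sees by lifting the coefficients to $\Z$.

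A form on a simplicial complex is a family of forms on its simplices that is compatible with restriction to faces. A triangular matrix of forms is \emph{tame} if its $(i,j)$ entry has size $\leq j-i$. Tameness is preserved by sums, products, $d$, and inversion of unitriangular matrices of functions.

\subsection{The connection}
A \emph{chart} of $Y$ is an open subset identified with $\R^{\nu-2r}\times\C^r$ in such a way that the $D_\alpha$ which meet it become the hyperplanes $z_\alpha=0$. Fix a metric on $Y$, and $\epsilon>0$ such that every ball of radius $2\epsilon$ lies in a chart. Triangulate $Y$ transversally to the $D_\alpha$, by simplices of diameter $<\epsilon/2$. Let $\cA$ be the algebra of forms on $Y$. For a set $S$ of indices, let $Y_S$ be the union of the $\nu$-simplices which meet $D_\alpha$ for every $\alpha\in S$.

\begin{lemma}\label{connection}
\textup{(a)} There is a tame $\fg$-valued $1$-form $\omega^0$ on $Y$ such that $d\omega^0+\omega^0\omega^0=0$ and $\int_Y\vol(\omega^0)\neq0$.

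\textup{(b)} There are a tame $\fn$-valued $1$-form $\omega$ on $Y$ with $a_k(\omega)=a_k^0(\omega^0)$ for all $k$, closed $2$-forms $\eta_\alpha$ of size $\leq2$ which vanish on all simplices missing $D_\alpha$, and $\fn'$-valued functions $N_\alpha$ on $Y_{\{\alpha\}}$ whose $(i,j)$ entries have size $\leq j-i-2$, such that
\begin{equation}\label{structure}
d\omega+\omega\omega=\sum_\alpha\eta_\alpha N_\alpha,\qquad dN_\alpha=[N_\alpha,\omega],\qquad [N_\alpha,N_\beta]=0.
\end{equation}

\textup{(c)} For each $S$ there is a tame $U$-valued function $g_S$ on $Y_S$ such that $g_S^{-1}N_\alpha g_S$ is locally constant for all $\alpha\in S$.
\end{lemma}

\begin{proof}
(a) Lift the vertices of $Y$ to the pullback of $G(\R)\to M$. This labels each oriented edge $ab$ by an element $g^0_{ab}\in G(\Z)$. On a simplex with vertices $0,\dots,q$, let $k=\sum_at_ag^0_{0a}$ and $\omega^0=k^{-1}dk$. Over $\R$, the functions $k$ define a map $Y\to M$ which is homotopic to the given one, because $G(\R)$ is contractible. The form $\omega^0$ is the pullback of the Maurer--Cartan form along this map, so $\int_Y\vol(\omega^0)=\pm[F':F]$. Since $\omega^0$ is tame and has integer coefficients, we may reduce modulo $p$.

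(b) Lift the vertices to the $U(\F_p)$-covering in such a way that the edge labels $g_{ab}\in U(\F_p)$ have the same superdiagonal as the $g^0_{ab}$ modulo $p$. Given a simplex, choose a chart which contains the $\epsilon$-balls around its vertices. Trivialize the covering over the universal covering of the complement of the hyperplanes, and choose branches of the $\arg z_\alpha$ at each vertex. Then
\[g_{ab}=k_a^{-1}\exp\Big(\sum_\alpha m_\alpha(ab)L_\alpha\Big)k_b.\]
Here $k_a\in U(\F_p)$, the integer $m_\alpha(ab)$ is the winding number of $z_\alpha$ along $ab$ relative to the chosen branches, and the $L_\alpha$ are, up to sign, the logarithms of the local monodromies. They commute and lie in $\fn'$. Define
\[\psi_\alpha=\sum_{a,b}m_\alpha(ab)t_a\,dt_b,\qquad \tilde k_a=\exp\Big(-\sum_{\alpha,b}m_\alpha(ab)t_bL_\alpha\Big)k_a,\qquad k=\sum_at_a\tilde k_a,\]
\[\eta_\alpha=d\psi_\alpha,\qquad N_\alpha=k^{-1}L_\alpha k,\qquad \omega=k^{-1}dk+\sum_\alpha\psi_\alpha N_\alpha.\]

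A change of branches replaces $m_\alpha(ab)$ by $m_\alpha(ab)+\mu_a-\mu_b$ and $k_a$ by $\exp(\mu_aL_\alpha)k_a$. With $\mu=\sum_b\mu_bt_b$, it replaces $\psi_\alpha$ by $\psi_\alpha-d\mu$ and $k$ by $\exp(\mu L_\alpha)k$. Hence it does not change $\eta_\alpha$, $N_\alpha$ or $\omega$. Neither does a change of trivialization. By normalizing $k_0=1$ and $m_\alpha(0b)=0$, one sees that these forms depend only on the edge labels, the intersection numbers of triangles with the $D_\alpha$, and the monodromies of small loops based at a vertex. They therefore glue. If the simplex misses $D_\alpha$, we may take $m_\alpha=0$.

Equations \eqref{structure} follow by differentiation. The $(i,j)$ entry of $\tilde k_a$ has size $\leq(j-i)/2$, so $k$ is tame, and the size bounds follow. The superdiagonal of $\omega$ is that of $\sum_a g_{0a}\,dt_a$, and so it agrees with that of $\omega^0$.

(c) On a connected component of $Y_S$, the values of the tuple $(N_\alpha)_{\alpha\in S}$ at the vertices are all conjugate. Choose $c_a\in U(\F_p)$ such that $c_a^{-1}N_\alpha(a)c_a=N_\alpha^0$ does not depend on the vertex $a$. Then $L_\alpha\tilde k_ac_a=\tilde k_ac_aN^0_\alpha$ for all $a$, and we may take $g_S=k^{-1}\sum_at_a\tilde k_ac_a$.
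\end{proof}

\section{The key proposition}

\subsection{Admissible cochains}
In this subsection we extend scalars to $\cl\F_p$. A matrix $N\in\fn'$ is \emph{inert} if it lies in the span of $e_{1n},e_{2,n+1},e_{1,n+1}$ and satisfies $N_{1n}\neq0$ or $N_{2,n+1}=0$. This property is invariant under conjugation by $U$, and so are the entries $N_{1n}$ and $N_{2,n+1}$ of an inert matrix.

Let $\mathbf N=(N_1,\dots,N_t)$, with $t\geq1$, be commuting elements of $\fn'$, and let $\fz$ be their centralizer in $\fn$. We call $y\in\Lambda\fn^*$ \emph{$\mathbf N$-admissible} if
\[y(N_1,\dots,N_t,X_1,\dots,X_q)=0\]
whenever at most $t-1$ of the $X_b\in\fn$ lie outside $\fz$. We call $y$ \emph{admissible} if it is $\mathbf N$-admissible for every such tuple of non-inert matrices. Both conditions are linear in $y$, and both are preserved by multiplication by any $a_k$.

A \emph{relation} in a set $\Theta$ of coordinates $u_{ij}$ is a linear combination of them which vanishes on $\fz$. We will use the following evident criterion.
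\begin{itemize}
\item[$(*)$] The exterior product of the elements of $\Theta$ is $\mathbf N$-admissible if the vectors $(u(N_\alpha))_{u\in\Theta}$, $1\leq\alpha\leq t$, are linearly dependent, or if $\Theta$ has $t$ independent relations.
\end{itemize}
For each $N=N_\alpha$, the entry $(k,k+3)$ of the equation $NX=XN$ gives
\begin{equation}\label{short}
N_{k,k+2}\,a_{k+2}=N_{k+1,k+3}\,a_k\quad\text{on }\fz.
\end{equation}

\begin{lemma}\label{relations}
Let $3\leq i<j\leq n$. Suppose that the $(i-1)$-th rows of $N_1,\dots,N_t$, restricted to the columns $\leq j$, are linearly independent. Put
\[R=\{u_{i-1,l}:i\leq l\leq j\},\qquad \Theta=R\cup\{a_k:k\leq j,\ k\neq i-1,i\}.\]
\begin{enumerate}
\item[(a)] Let $L\subset\{i+1,\dots,j\}$ be the set of the $t$ pivot columns of these restricted rows. For $l\in L$, the form $a_l$ agrees on $\fz$ with a linear combination of $R$.
\item[(b)] The set $\Theta$ has at least $t+1$ independent relations, except possibly when $t=1$ and $(N_1)_{i-2,i}\neq0$.
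\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varepsilon_k$ be the standard row vectors, and write $\equiv$ for equality in the columns $\leq j$. Put $\phi_\alpha=\varepsilon_{i-1}N_\alpha$ and $\phi'_\alpha=\varepsilon_{i-2}N_\alpha$. Let $\fz_0=\{X\in\fz:\varepsilon_{i-1}X\equiv0\}$ be the common kernel of $R$ in $\fz$.

(a) If $X\in\fz_0$, then $\phi_\alpha X=\varepsilon_{i-1}XN_\alpha$ vanishes in the columns $\leq j+1$. If a combination $\phi$ of the $\phi_\alpha$ has its first nonzero entry in column $l\leq j$, then the entry $l+1$ of $\phi X$ is a nonzero multiple of $a_l(X)$. Hence $a_l$ vanishes on $\fz_0$.

(b) Suppose that all relations in $\Theta$ are spanned by those of (a). Then $R$ is linearly independent on $\fz$, and $a_{i-2}(A)=1$ for some $A\in\fz_0$. The first fact gives $X_0\in\fz$ with $\varepsilon_{i-2}A\equiv\varepsilon_{i-1}(1+X_0)$. Since $\fz$ is an associative algebra and $A\fz\subset\fz_0\cap\fn'$, we may replace $A$ by $A(1+X_0)^{-1}$. Then
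\[\varepsilon_{i-2}A\equiv\varepsilon_{i-1},\qquad\varepsilon_{i-1}A\equiv0.\]
It follows that $\phi'_\alpha A\equiv\phi_\alpha$ and $\phi_\alpha A\equiv0$. Therefore the $2t$ rows $\phi_\alpha,\phi'_\alpha$ are independent in the columns $\leq j$. Let $L'\subset\{i,\dots,j\}$ be the set of their $2t$ pivot columns.

Let $X\in\fz_0$ satisfy $a_{i-2}(X)=0$. Choose $X_1\in\fz$ with $\varepsilon_{i-1}X_1\equiv\varepsilon_{i-2}X$. Then $X-AX_1\in\fz$ has the same superdiagonal as $X$, and its rows $i-2$ and $i-1$ are both $\equiv0$. The argument of (a) gives $a_l(X)=0$ for all $l\in L'$. Thus each $a_l$ with $l\in L'$ agrees on $\fz$ with a combination of $R$ and $a_{i-2}$. This yields $|L'\setminus\{i\}|$ independent relations in $\Theta$, so $|L'\setminus\{i\}|\leq t$. Hence $t=1$ and $i\in L'$, which means that $(N_1)_{i-2,i}\neq0$.
\end{proof}

For $3\leq i<j\leq n$ and $\ell=j-i$, define $y_0,\dots,y_\ell\in\Lambda^\ell\fn^*$ by
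\begin{equation}\label{ys}
y(s)=\bigwedge_{l=i+1}^j(u_{i-1,l}+s\,u_{il})=\sum_{m=0}^\ell s^my_m.
\end{equation}
The differential of the $l$-th factor is $-a_{i-1}u_{il}$ modulo the preceding factors. Hence $dy(s)=-a_{i-1}\,\partial y/\partial s$, that is,
\begin{equation}\label{dy}
dy_m=-(m+1)\,a_{i-1}\,y_{m+1},\qquad\text{where }y_{\ell+1}=0.
\end{equation}

\begin{lemma}\label{adm}
The cochain $y_ma_\Sigma$ is admissible in each of the following cases:
\begin{enumerate}
\item[(i)] $\Sigma=[1,j]\setminus\{i\}$ or $\Sigma=[1,j]\setminus\{i-1\}$;
\item[(ii)] $i\geq4$ and $\Sigma=[1,j]\setminus\{i-1,i\}$;
\item[(iii)] $i=3$, $j\geq5$, $m=\ell-1$, and $\Sigma=[1,j]\setminus\{2,3\}$ or $\Sigma=[1,j]\setminus\{3,4\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\mathbf N$, and call it exceptional if $t=1$ and $(N_1)_{i-2,i}\neq0$. All the $y_ma_\Sigma$ are $\mathbf N$-admissible as soon as $y(s)a_\Sigma$ is so for every $s\in\cl\F_p$. Conjugation by $1+se_{i-1,i}$ reduces this to the case $s=0$, and it does not change the entries $(k,k+2)$ of the $N_\alpha$. By $(*)$ we may then assume that Lemma \ref{relations} applies. Note that $a_{i-1}\in R$, and that removing one coordinate from a set lowers the number of independent relations by at most one.

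(i) For the first $\Sigma$, the set of factors is $\Theta$, and Lemma \ref{relations}(a) suffices. For the second, it is $(\Theta\cup\{a_i\})\setminus\{a_{i-1}\}$. The set $\Theta\cup\{a_i\}$ has $t+1$ independent relations. This follows from Lemma \ref{relations}(b) or, in the exceptional case, from Lemma \ref{relations}(a) and \eqref{short} with $k=i-2$.

(ii) The set of factors is $\Theta\setminus\{a_{i-1}\}$. Again $\Theta$ has $t+1$ independent relations; in the exceptional case use \eqref{short} with $k=i-3$.

(iii) The set of factors is $\Theta\setminus\{a_2\}$ or $\Theta\setminus\{a_4\}$, so only the exceptional case needs an argument. Let $N=N_1$, so that $N_{13}\neq0$. If $4\notin\Sigma$ and $N_{24}=0$, then $4\notin L$ for every $s$, and Lemma \ref{relations}(a) suffices.

In the remaining cases we show that $y_{\ell-1}a_\Sigma$ restricts to zero on $\fz$, which is enough because $t=1$. By \eqref{short}, $a_3$ is a multiple of $a_1$ on $\fz$. Hence the restriction equals $u_{24}u_{35}\cdots u_{3j}\,a_\Sigma$. If $N_{35}\neq0$, then $a_5$ is a multiple of $a_3$ by \eqref{short}, so $a_1a_5=0$ on $\fz$. If $N_{35}=0$, the entries $(1,5)$ and $(2,5)$ of $NX=XN$ give
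\[N_{13}u_{35}+N_{14}a_4=N_{25}a_1,\qquad N_{24}a_4=0\qquad\text{on }\fz.\]
Since $4\in\Sigma$ or $N_{24}\neq0$, we get $u_{35}a_\Sigma=0$ on $\fz$.
\end{proof}

\begin{lemma}\label{adm-last}
The cochain $u_{24}\cdots u_{2,n-1}\,u_{2,n+1}\,a_{[1,n-1]}$ is admissible.
\end{lemma}

\begin{proof}
Let $N_1,\dots,N_t$ be non-inert. By $(*)$ we may assume that their second rows have rank $\geq t-1$ in the columns $\leq n-1$. Let $L$ be the set of pivot columns of these restricted rows. Lemma \ref{relations}(a), applied to a subtuple with $i=3$ and $j=n-1$, expresses each $a_l$ with $l\in L$ in terms of $a_2,u_{24},\dots,u_{2,n-1}$. It remains to find one nonzero relation among the $a_k$ with $k\in[1,n-1]\setminus L$.

Let $l$ be the first column in which some $N=N_\alpha$ is nonzero. All elements of $L$ are $\geq l$. For $X\in\fz$, the column $l$ of $XN=NX$ is zero. If the lowest nonzero entry in column $l$ of $N$ lies in a row $k\geq2$, we get $a_{k-1}=0$ on $\fz$, with $k-1\leq l-3$, and we are done.

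So we may assume that column $l$ of every $N_\alpha$ is concentrated in the first row. Then $l\notin L$, and $l\leq n$ because $N$ is not inert. The column $l+1$ of $XN=NX$ has first entry $N_{1l}a_l(X)$, and its other entries vanish. If the lowest nonzero entry in column $l+1$ of $N$ lies in a row $k\geq3$, we again get $a_{k-1}=0$, with $k-1\leq l-2$. Otherwise $N_{1l}a_l=N_{2,l+1}a_1$ on $\fz$, and $l\leq n-1$ because $N$ is not inert.
\end{proof}

\subsection{An integral for admissible cochains}
Consider the differential graded algebra
\[\cB=\Lambda\fn^*\otimes\Lambda\fg^*\otimes\F_p[h_1,\dots,h_n],\qquad dh_k=a_k-a_k^0,\]
where $h_k$ has degree $0$ and weight $1$. Put $\cT=\Lambda\fg^*\otimes\F_p[h_1,\dots,h_n]$. From now on, \emph{all cochains $y\in\Lambda\fn^*$ are assumed not to involve $u_{1l}$ for $l\geq3$.}

The values of the function $N_\alpha$ are all conjugate. We call the index $\alpha$ inert if they are inert. In this case $(N_\alpha)_{1n}$ and $(N_\alpha)_{2,n+1}$ are constants. Define a closed $2$-form by
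\[\delta=\sum_{\alpha\text{ inert}}(N_\alpha)_{2,n+1}\,\eta_\alpha\in\cA.\]

\begin{prop}\label{key}
Consider the span in $\cA\otimes\cB$ of the products $\xi b$ of total degree $\nu$, where $\xi\in\cA$ has size $\leq n$ and $b\in\cB$ has weight $\leq w_0$. It carries a linear form $I$ with the following properties.
\begin{enumerate}
\item We have $I(\vol)\neq0$. The value of $I$ does not change when a factor $a_k(\omega)\in\cA$ is replaced by $a_k^0\in\cB$.
\item Let $y$ be admissible, $\tau\in\cT$, and $\xi\in\cA$. If $y$ does not involve $u_{2,n+1}$, then $I(d(\xi y\tau))=0$. In general,
\[I(d(y\tau))=-I\Big(\delta\,\frac{\partial y}{\partial u_{2,n+1}}\,\tau\Big).\]
\end{enumerate}
\end{prop}

The form $I$ will be integration over $Y$, corrected by terms supported near the intersections of the $D_\alpha$. We first construct the chains over which these terms are integrated.

A \emph{$q$-cube on $S$} is a tame $U$-valued function $g$ on $[0,1]^q\times Y_S$. Put $N^g_\alpha=g^{-1}N_\alpha g$. We say that $g$ is \emph{thin} if there is a nonempty $T\subset S$ such that the tuple $(N^g_\alpha)_{\alpha\in T}$ is locally constant along $Y_S$ and involves at most $|T|-1$ of the coordinates $\lambda_1,\dots,\lambda_q$.

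Let $C_*(S)$ be the normalized cubical chain complex generated by the cubes on $S$. The thin cubes span a subcomplex. For $S'\subset S$, restriction to $Y_S$ gives a chain map $C_*(S')\to C_*(S)$ which preserves thinness. Two cubes $g,g'$ are joined by the linear homotopy $(1-\lambda)g+\lambda g'$, which is again a cube. Taking $g'=1$, we see that the reduced homology of $C_*(S)$ is zero. We fix a total order on the indices.

\begin{lemma}\label{chains}
There are chains $\gamma_S\in C_{|S|}(S)$, with $\gamma_\emptyset$ the constant function $1$, such that for $S=\{\alpha_1<\dots<\alpha_t\}$ with $t\geq 1$ we have
\[\partial\gamma_S=\sum_{i=1}^t(-1)^{i-1}\gamma_{S\setminus\alpha_i}+\kappa_S,\qquad\text{with $\kappa_S$ a combination of thin cubes.}\]
\end{lemma}

\begin{proof}
For $t=1$, take the linear homotopy from the thin $0$-cube $g_S$ to $1$. Let $t\geq2$, and let $z$ be the alternating sum in the statement. By induction, $\partial z$ is a thin reduced cycle of dimension $t-2$. It suffices to find a thin chain $\kappa_S$ with $\partial\kappa_S=-\partial z$, for then the cycle $z+\kappa_S$ is a boundary.

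Choose a vertex $x_0$ in each connected component of $Y_S$. For a thin $(t-2)$-cube $g$, define on that component
\[g'(\lambda,x)=g_S(x)\,g_S(x_0)^{-1}g(\lambda,x_0).\]
For all $\alpha\in S$ we have $N_\alpha^{g'}(\lambda,x)=N_\alpha^g(\lambda,x_0)$. If $T$ shows that $g$ is thin, then $N^{g'}_\alpha=N^g_\alpha$ for $\alpha\in T$. The equation $N_\alpha\tilde g=\tilde gN_\alpha^g$ is linear in $\tilde g$, so it holds along the linear homotopy from $g$ to $g'$. This homotopy is therefore thin.

The linear homotopy from $g'$ to $g_S$ is thin as well, with $T=S$. Indeed, it has dimension $t-1$, and it is the product of $g_S$ and a function which is locally constant along $Y_S$. Both homotopies are compatible with faces, and they end at the constant cube $g_S$. Applied to $\partial z$, they give the required chain.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Let $g$ be a cube on $S$, and put $\omega^g=g^{-1}\omega g+g^{-1}dg$. Equations \eqref{structure} also hold for $\omega^g$ and the $N_\alpha^g$. Over a $\nu$-simplex of $Y_S$, adjoin a closed formal variable $\theta_\alpha$ of degree $1$ for each $D_\alpha$ which meets the simplex. Let $\Omega=\omega^g+\sum\theta_\alpha N_\alpha^g$. By \eqref{structure},
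\[d\Omega+\Omega\Omega=\sum_\beta\eta_\beta N^g_\beta=\sum_\beta\eta_\beta\,\partial_\beta\Omega,\qquad\text{where }\partial_\beta=\partial/\partial\theta_\beta.\]
Let $\Phi$ be the $\cA$-algebra homomorphism on $\cA\otimes\cB$ which sends $u_{ij}$, $u^0_{ij}$ and $h_k$ to $\Omega_{ij}$, $\omega^0_{ij}$ and $g_{k,k+1}$, respectively. Checking on generators, we find
\begin{equation}\label{defect}
\Phi(db)=d\Phi(b)-\sum_\beta\eta_\beta\,\partial_\beta\Phi(b).
\end{equation}

For $S=\{\alpha_1<\dots<\alpha_t\}$, let $\partial_S$ be the operator $\partial_{\alpha_t}\cdots\partial_{\alpha_1}$ followed by setting all $\theta_\beta$ equal to $0$. Put $\eta_S=\prod_{\alpha\in S}\eta_\alpha$ and $\epsilon_S=(-1)^{t(t+1)/2}$. Define
\[I(b)=\sum_S\epsilon_S\int_{\gamma_S\times Y}\eta_S\,\partial_S\Phi(b),\]
where $S$ runs over all sets of non-inert indices, and the integrand is extended by zero outside $Y_S$. The size of each $\eta_\alpha$ is compensated by the bound on the entries of $N_\alpha$ in Lemma \ref{connection}(b), which also holds for $N_\alpha^g$. So the integrands have size $\leq w_0+n<p$, and the integrals make sense. Property (1) follows from Lemma \ref{connection}, since only $S=\emptyset$ contributes to $I(\vol)$.

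By \eqref{defect} and Stokes' formula,
\[I(db)=\sum_S\epsilon_S\Big((-1)^{|S|}\int_{\partial\gamma_S\times Y}\eta_S\,\partial_S\Phi(b)-\sum_{\beta\notin S}\int_{\gamma_S\times Y}\eta_S\eta_\beta\,\partial_S\partial_\beta\Phi(b)\Big).\]
We have $\partial_{S\setminus\alpha_i}\partial_{\alpha_i}=(-1)^{i-1}\partial_S$ and $(-1)^{|S|}\epsilon_S=\epsilon_{S\setminus\alpha_i}$. Hence the terms with $\beta$ non-inert cancel against the alternating sums of Lemma \ref{chains}. Let now $b=\xi y\tau$. The terms with $\beta$ inert vanish if $y$ does not involve $u_{2,n+1}$, and for $\xi=1$ they add up to the right-hand side in (2). What remains are the integrals over the chains $\kappa_S$.

It is thus enough to show that $\partial_S\Phi(y)=0$ on a thin cube $g$. Let $T\subset S$ be as in the definition of thinness. Fix a point, and let $\fz$ be the centralizer of the values of $(N^g_\alpha)_{\alpha\in T}$ at this point. Since $dN^g_\alpha=[N^g_\alpha,\omega^g]$, the form $\omega^g$ sends all coordinate tangent vectors into $\fz$, with at most $|T|-1$ exceptions. The $N^g_\beta$ with $\beta\in S\setminus T$ lie in $\fz$ too. Up to sign, $\partial_S\Phi(y)$ is obtained by inserting the $N^g_\alpha$, $\alpha\in S$, into $y$ and evaluating the remaining arguments on $\omega^g$. It vanishes at our point because $y$ is admissible. A polynomial form which vanishes at all $\cl\F_p$-points is zero.
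\end{proof}

\section{Moving between rows}

Let $\cN\subset\cB$ be the span of the elements $d(y\tau)$ of weight $\leq w_0$, where $\tau\in\cT$ and $y$ is admissible and does not involve $u_{2,n+1}$. By Proposition \ref{key}, the linear form $I(\xi\,\cdot)$ vanishes on $\cN$ when $\xi$ is closed. In this section we compute in $\cB/\cN$. All cochains and cycles are homogeneous in degree and weight, no cochain involves $u_{2,n+1}$, and $\sim$ means equality up to a factor in $\F_p^\times$.

For $\Sigma\subset[1,n]$, let $\cT_\Sigma=\Lambda\fg^*\otimes\F_p[h_k:k\in\Sigma]$, with the differential $D$ which extends that of $\Lambda\fg^*$ and satisfies $Dh_k=-a_k^0$. For $\tau\in\cT_\Sigma$ we have
\begin{equation}\label{dD}
d\tau=D\tau+\sum_{k\in\Sigma}a_k\frac{\partial\tau}{\partial h_k}\quad\text{in }\cB.
\end{equation}

Setting $h_k=a_k^0=0$ for $k\in\Sigma$ defines a restriction map $\cT_\Sigma\to\Lambda\fg_\Sigma^*$. It is a quasi-isomorphism in weights $<p$. To see this, filter by the weight in the variables $h_k,a_k^0$ with $k\in\Sigma$. The associated graded complex is the tensor product of $\Lambda\fg^*_\Sigma$ and the polynomial de Rham complex in these variables, and the latter is acyclic in weights $1,\dots,p-1$.

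The Lie algebra $\fg_\Sigma$ is nilpotent, so contraction with a volume form identifies its homology with its cohomology. Thus a class $c\in H_*(\fg_\Sigma)$ determines a $D$-cocycle $\tau_c\in\cT_\Sigma$, up to $D$-coboundaries. If $ya_\Sigma$ is closed and admissible, and the weight of $y$ is at most that of $c$, we put
\[[y,c]_\Sigma=y\,a_\Sigma\,\tau_c\in\cB/\cN.\]
This is well defined by \eqref{dD}. The condition on weights will hold in all our applications.

\begin{lemma}\label{rules}
Let $k\notin\Sigma$ and $\Sigma^+=\Sigma\cup\{k\}$. Let $c$ be a cycle of $\fg_{\Sigma^+}$, and let $x_k$ be the derivation $\operatorname{ad}(e_{k,k+1})$.
\begin{enumerate}
\item[(a)] If $ya_\Sigma$ is closed and admissible, then $[y,c]_\Sigma\sim[y,c]_{\Sigma^+}$.
\item[(b)] If $C=e_{k,k+1}\wedge c$ is a cycle of $\fg_\Sigma$, we may take $\tau_c=\pm\tau_C$. In particular, if $ya_{\Sigma^+}$ is closed and admissible, then $[a_ky,C]_\Sigma\sim[y,c]_{\Sigma^+}$.
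\item[(c)] If $dy=a_ky'$, if $ya_\Sigma$ is admissible, and if $y'a_{\Sigma^+}$ is closed and admissible, then $[y',c]_{\Sigma^+}\sim[y,x_kc]_{\Sigma^+}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tau=\tau_c\in\cT_{\Sigma^+}$.

(a) Let $\tilde\tau$ be the primitive of $\tau$ with respect to $h_k$ which vanishes at $h_k=0$. Since $D$ commutes with $\partial/\partial h_k$, the element $D\tilde\tau$ does not depend on $h_k$. Hence $D\tilde\tau=-a_k^0\,\tau|_{h_k=0}$. This is a cocycle of $\cT_\Sigma$ which corresponds, up to sign, to the class of $c$ in $H_*(\fg_\Sigma)$. Now use $d(ya_\Sigma\tilde\tau)=\pm ya_\Sigma(D\tilde\tau+a_k\tau)$.

(b) The restriction of $\tau_C$ to $\fg_{\Sigma^+}$ is, up to sign, the contraction of the volume form with $c$.

(c) By \eqref{dD}, $d(ya_\Sigma\tau)=\pm y'a_{\Sigma^+}\tau\pm ya_{\Sigma^+}\,\partial\tau/\partial h_k$. The anticommutator of $D$ with contraction by $e_{k,k+1}$ is the coadjoint action of $e_{k,k+1}$ minus $\partial/\partial h_k$. Hence $\partial\tau/\partial h_k$ corresponds to $\pm x_kc$.
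\end{proof}

\begin{prop}\label{rows}
Suppose that $j=n$ and $z=1$, or that $n\geq6$, $j=n-1$ and $z=e_{2n}\wedge e_{n,n+1}$. Then
\[[u_{24}\cdots u_{2j},\ e_{24}\wedge\dots\wedge e_{2j}\wedge z]_{[1,j]}\sim[1,z]_{[1,j]}.\]
\end{prop}

\begin{proof}
In both cases $j\geq5$. The factors of $z$ commute in $\fg$ with each other and with all $e_{kl}$ such that $2\leq k<l\leq j$. For $2\leq i\leq j-1$ put
\[P_i=[u_{i,i+2}\cdots u_{ij},\ e_{i,i+2}\wedge\dots\wedge e_{ij}\wedge z]_{[1,j]}.\]
These symbols are defined by \eqref{dy} and Lemma \ref{adm}(i), and $P_{j-1}=[1,z]_{[1,j]}$. We prove that $P_i\sim P_{i-1}$ for $3\leq i\leq j-1$.

Use the notation \eqref{ys}, and put $\Sigma=[1,j]\setminus\{i\}$, $x=x_{i-1}$ and $c=e_{i,i+1}\wedge\dots\wedge e_{ij}\wedge z$. Lemma \ref{rules}(b) gives $P_i\sim[y_\ell,c]_\Sigma$. The derivation $x$ sends $e_{il}$ to $e_{i-1,l}$, so
\[x^\ell c=\ell!\;e_{i-1,i+1}\wedge\dots\wedge e_{i-1,j}\wedge z.\]
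If $i\geq4$, then \eqref{dy} and Lemma \ref{adm}(ii) allow us to apply Lemma \ref{rules}(c) $\ell$ times. Together with Lemma \ref{rules}(a), this gives
\[[y_\ell,c]_\Sigma\sim[y_0,x^\ell c]_\Sigma\sim P_{i-1}.\]

Let $i=3$, and put $\Sigma^-=[1,j]\setminus\{3,4\}$. By Lemma \ref{adm}(iii) and Lemma \ref{rules}(c) and (a),
\[[y_\ell,c]_\Sigma\sim[y_{\ell-1},xc]_\Sigma\sim[y_{\ell-1},xc]_{\Sigma^-}.\]
We have $xc=\sum_{k=4}^jb_k\wedge z$, where $b_k$ is obtained from $e_{34}\wedge\dots\wedge e_{3j}$ by replacing $e_{3k}$ with $e_{2k}$. For $k\geq5$, the chain
\[e_{4k}\wedge e_{24}\wedge\bigwedge_{4\leq l\leq j,\ l\neq k}e_{3l}\]
of $\fg_{\Sigma^-}$ has boundary $\pm b_k\pm b_4$. The two signs are opposite, because $y_{\ell-1}$ is a cocycle on $\fg_{\Sigma^-}$ which takes the value $1$ on every $b_k$. Thus $xc$ is homologous to $\ell\,b_4\wedge z$ in $\fg_{\Sigma^-}$. The latter is a cycle of $\fg_{[1,j]}$. We now apply Lemma \ref{rules}(a) twice, and then Lemma \ref{rules}(c) $\ell-1$ times, as we may by Lemma \ref{adm}(i). We obtain
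\[[y_{\ell-1},xc]_{\Sigma^-}\sim[y_{\ell-1},b_4\wedge z]_{[1,j]}\sim[y_0,x^{\ell-1}(b_4\wedge z)]_{[1,j]}\sim P_2.\qedhere\]
\end{proof}

\section{Proof of Theorem \ref{main}}\label{final}

\begin{proof}[Proof of Theorem \ref{main}]
Let $F$ and $\chi_1,\dots,\chi_n$ be as in Section \ref{prelim}. We must derive a contradiction from the assumption made there. Put
\[r=u_{24}\cdots u_{2,n-1},\qquad v=e_{24}\wedge\dots\wedge e_{2,n-1},\qquad z=e_{2n}\wedge e_{n,n+1}.\]
Note that $v\wedge z$ is a cycle of $\fg_{[1,n-1]}$, because $e_{2,n+1}=0$ in $\fg$. By \eqref{dy} and Lemma \ref{adm}(i), we may define
\[P=[ru_{2n},\,v\wedge e_{2n}]_{[1,n]},\qquad Q=[r,\,v\wedge z]_{[1,n-1]}.\]

\emph{Step 1: $I(P)\neq0$.} By Proposition \ref{rows} and Lemma \ref{rules}(a), we have $P\sim[1,1]_{[1,n]}\sim[1,1]_\emptyset\sim\vol$. Now apply Proposition \ref{key}(1).

\emph{Step 2: $I(P)=\pm I(\delta Q)$.} Let $\tau=\tau_{v\wedge z}\in\cT_{[1,n-1]}$ and $y=r\,u_{2,n+1}\,a_{[1,n-1]}$. The cochain $ra_{[1,n-1]}$ is closed and divisible by $u_{23},\dots,u_{2,n-1}$. Hence
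\[d(y\tau)=\pm r\,u_{2n}\,a_{[1,n]}\,\tau,\]
which represents $\pm P$ by Lemma \ref{rules}(b). On the other hand, $(\partial y/\partial u_{2,n+1})\tau$ represents $\pm Q$. Since $y$ is admissible by Lemma \ref{adm-last}, the claim follows from Proposition \ref{key}(2).

\emph{Step 3: $I(\delta Q)=0$.} We first show that $Q\sim[y,c]_\Sigma$, where now
\[
(y,\ c,\ \Sigma)=\begin{cases}
(1,\ e_{23}\wedge e_{3,n+1},\ \{1\})&\text{if }n\geq6,\\
(u_{24},\ e_{24}\wedge e_{23}\wedge e_{36},\ \{1,3\})&\text{if }n=5.
\end{cases}
\]
If $n\geq6$, then $Q\sim[1,z]_\Sigma$ by Proposition \ref{rows} and Lemma \ref{rules}(a). If $n=5$, the cochain $u_{24}a_1a_3$ is closed, and it is admissible by $(*)$ and \eqref{short} with $k=1$. So $Q\sim[u_{24},e_{24}\wedge z]_\Sigma$ by Lemma \ref{rules}(a). In both cases, the chain $e_{23}\wedge e_{3n}\wedge e_{n,n+1}$ of $\fg_\Sigma$ has boundary $\pm z\pm e_{23}\wedge e_{3,n+1}$, and its factors commute with $e_{24}$. This proves that $Q\sim[y,c]_\Sigma$.

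Let $\alpha$ be inert, and put $\mu=(N_\alpha)_{1n}$ and $\mu'=(N_\alpha)_{2,n+1}$. If $\alpha$ contributes to $\delta$, then $\mu'\neq0$, and hence $\mu\neq0$. Let $\varphi=(N_\alpha)_{1,n+1}$. The entry $(1,n+1)$ of the equation $dN_\alpha=[N_\alpha,\omega]$ reads
\begin{equation}\label{corner}
d\varphi=\mu\,a_n(\omega)-\mu'a_1(\omega).
\end{equation}
The factors of $C=e_{n,n+1}\wedge c$ commute in $\fg$, so $C$ is a cycle of $\fg_\Sigma$ and $ya_\Sigma\tau_C$ is closed in $\cB$. Apply Proposition \ref{key} with $\xi=\varphi\eta_\alpha$, which has size $\leq n$. By \eqref{corner} we get
\[0=I\big(d(\varphi\eta_\alpha\,ya_\Sigma\tau_C)\big)=\pm I\big(\eta_\alpha\,ya_\Sigma\,(\mu a_n^0-\mu'a_1^0)\,\tau_C\big).\]
The cocycle $a_1^0\tau_C$ of $\cT_\Sigma$ restricts to zero on $\fg_\Sigma$, since $1\in\Sigma$, and so it is a $D$-coboundary. The cocycle $a_n^0\tau_C$ corresponds to $\pm c$. Therefore $\mu\,I(\eta_\alpha[y,c]_\Sigma)=0$. As $\mu\neq0$, we get $I(\eta_\alpha Q)=0$. Summing over $\alpha$ gives $I(\delta Q)=0$.

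The three steps contradict each other. Hence $\ang{\chi_1,\dots,\chi_n}$ does not vanish over any finite extension of $F$ of degree prime to $p$.
\end{proof}

\begin{rmk}
(1) The bound on $p$ is the one needed to integrate polynomial forms, and we do not claim that it is optimal. The factor $\ell!$ in the proof of Proposition \ref{rows} shows, however, that this argument cannot reach arbitrarily large $n$ for a fixed prime.

(2) The linear form $I$ and the cycles used above are additive in $Y$. This is why the obstruction survives extensions of degree prime to $p$. In particular, a splitting variety for the Massey product of Theorem \ref{main} has no zero-cycle of degree prime to $p$.
\end{rmk}

\end{document}
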